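\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\sn}{\mathsf{n}}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rise}{rise}
\DeclareMathOperator{\drop}{drop}

\title[Distance sets below the Falconer threshold]{Distance sets below the Falconer threshold: the sharp bound in even dimensions $d\ge 8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
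Let $d\ge 8$ be even. We prove that the distance set of a Borel set $X\subset\R^d$ has Hausdorff dimension at least $\min\{1,\hdim X+1-d/2\}$, and we construct compact sets that attain this bound whenever it is nonnegative. This determines the least possible dimension of a distance set for every value of $\hdim X$. For sets that do not concentrate near hyperplanes, we show that the loss below the threshold $d/2$ is smaller by a factor of order $d$. The proof combines the recursion behind the recent solution of Falconer's conjecture with multilinear projection estimates and a minimax lemma for hyperplanes.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The dimension of distance sets}

Let $\Delta(X)=\{|x-y|:x,y\in X\}$ be the distance set of $X\subset\R^d$. Falconer \cite{Falconer} asked how small $\Delta(X)$ can be when the Hausdorff dimension of $X$ is prescribed. For dimensions, the problem is to compute
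\[
 F_d(s)=\inf\{\hdim\Delta(X): X\subset\R^d \text{ Borel},\ \hdim X=s\}.
\]
He proved that $F_d(s)\ge\min\{1,s-(d-1)/2\}$, and he used sets built from lattices to show that $F_d(s)\le 2s/d$.

Most later work concerns the range $s>d/2$; see for example \cite{Mattila87,DuZhang,GIOW,KS}. There the problem was recently settled by OpenAI \cite{OpenAI}, who proved Falconer's conjecture: if $\hdim X>d/2$, then $\Delta(X)$ has positive length. Further accounts and refinements are in \cite{ILLLR,BIY}.

At $s=d/2$, Bourgain \cite{Bourgain}, building on Katz and Tao \cite{KatzTao}, improved on Falconer's value $1/2$ in the plane. Shmerkin and Wang \cite{SW} obtained full dimension for sets whose Hausdorff and packing dimensions both equal $d/2$, and explicit bounds for general sets. For $d\ge4$ their general bounds are for lower Minkowski dimension only, because of possible concentration near hyperplanes. For $s<d/2$ and large $d$, we know of no improvement on Falconer's lower bound in the literature.

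Our main result determines $F_d$ for all even $d\ge 8$.

\begin{theorem}\label{thm:main}
Let $d\ge 8$ be even. Then
\[
 F_d(s)=\begin{cases}0 & \text{if } 0\le s\le d/2-1,\\ s+1-d/2 &\text{if } d/2-1\le s\le d/2,\\ 1&\text{if } d/2\le s\le d,\end{cases}
\]
and the infimum is always attained by a compact set.
\end{theorem}

Thus Falconer's lower bound can be raised by exactly $1/2$, and lattices are not extremal for any $s\in(0,d/2)$. Theorem \ref{thm:main} is the combination of the next two results. Put
\[
 \gamma_m=\frac{20m-4}{4m^2+3m+1}.
\]
Then $\gamma_2=36/23$, $\gamma_3=28/23$, $\gamma_4=76/77$, and $\gamma_m<5/m$. In particular $\gamma_m<1$ for $m\ge4$.

\begin{theorem}\label{thm:lower}
Let $m\ge2$, and let $X\subset\R^{2m}$ be a Borel set with $\hdim X\ge s$, where $s\le m$. Then
\[
 \hdim\Delta(X)\ge 1-\max\{1,\gamma_m\}\,(m-s).
\]
\end{theorem}

\begin{theorem}\label{thm:example}
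Let $m\ge2$ and $0\le s\le m$. There is a compact set $X\subset\R^{2m}$ with $\hdim X=s$ and $\hdim\Delta(X)\le\max\{0,s+1-m\}$.
\end{theorem}

The sets in Theorem \ref{thm:example} lie very close to finite unions of $m$-planes at infinitely many scales. Some concentration of this kind is necessary when $m\ge4$. We write $A^{(r)}$ for the closed $r$-neighborhood of $A$.

\begin{theorem}\label{thm:spread}
Let $m\ge2$ and $m-1<s<m$. Let $\mu$ be a compactly supported probability measure on $\R^{2m}$. Suppose that for some $C,\kappa>0$,
\[
 \mu(B(x,r))\le Cr^s\quad\text{and}\quad \mu(H^{(r)})\le C(\log(1/r))^{-\kappa}
\]
for all $x$, all hyperplanes $H$ and all $r<1/2$. Then $\hdim\Delta(\supp\mu)\ge 1-\gamma_m(m-s)$.
\end{theorem}

Falconer's lattice sets carry such measures, so here $\gamma_m<5/m$ cannot be replaced by anything smaller than $1/m$. We do not obtain the sharp answer for $d=4$ or $d=6$, and we do not treat odd dimensions or pinned distances; see Section \ref{sec:remarks}.

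\subsection{Methods}

Let $d=2m$, and let $\mu,\nu$ be separated measures of dimension $m-\e$. We must show that the dimension of the distances between them falls short of $1$ by at most $\e$.

\subsubsection{The Fourier recursion}
The argument of \cite{OpenAI} can be run below the threshold, where it loses $2\e$ instead of $\e$. It does better at a scale near which the measures have more than their guaranteed dimension. Section \ref{sec:fourier} proves an estimate that records both facts. The ideas in that section are not ours. The two moves and the potential with two depths are from \cite{OpenAI}, and we follow the descriptions in \cite{ILLLR,BIY}, in particular the treatment of the angular cutoffs in \cite{ILLLR}. We give a full proof because we need a different statement.

\subsubsection{Using $m$ directions at once}
Suppose that $\mu$ gives small mass to thin neighborhoods of hyperplanes. If many directions from a point $y$ towards $\mu$ are bad, then so are $m$ transversal ones, and their defects add up on the $m$-plane that they span. By iterating Ren's radial projection theorem \cite{Ren}, we show that this $m$-plane obeys the same estimates as a single line. The losses in the classical projection arguments of Kaufman and Falconer are therefore divided by $m$. Related iterations of radial projections appear in \cite{BOZ,Sharp}. We feed these estimates into the linearization method of \cite{KS,SW}. That method works at the scales where the Fourier estimate is weak, and together they give the loss $\gamma_m\e$.

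\subsubsection{Hyperplanes}
If $\nu$ lies extremely close to a hyperplane and $\mu$ does not, the problem is linear and the loss is at most $\e$. A general measure can pass between the flat and the spread behavior infinitely often, at different scales in different places. We handle this with a short list of hyperplanes that, for most points, is at least as close as any single competing hyperplane. Its existence is an instance of the stable committee theorem of Jiang, Munagala and Wang \cite{JMW}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation and quotes two known results. Section \ref{sec:proj} contains the projection estimates and Section \ref{sec:fourier} the Fourier estimate. Theorems \ref{thm:lower} and \ref{thm:spread} are proved in Section \ref{sec:dist}, and Theorem \ref{thm:example} in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

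\subsection{Notation}
Throughout, $d=2m\ge4$, $\alpha\in(m-1,m)$ and $\e=m-\alpha$. We write $|\mu|$ for total mass, $\mu_Q$ for the normalized restriction of $\mu$ to $Q$, $B_r$ for any ball of radius $r$, and $P_V$ for the orthogonal projection onto $V$. The sections of a set $G$ of pairs $(x,y)$ are $G_x$ and $G^y$. An $r$-tube is the $r$-neighborhood of a line. A set $S\subset\R$ is \emph{$(\delta,\sigma)$-small} if it can be covered by $\delta^{-\sigma}$ intervals of length $\delta$. We put
\[
 G_S=\{(x,y):|x-y|\in S\}.
\]

In \S\S\ref{ss:uniform}, \ref{ss:thin}, \ref{ss:multi}, in Section \ref{sec:fourier} and in the proof of Proposition \ref{prop:spread}, the scale $\delta$ runs through a sequence tending to $0$, and measures and sets may depend on $\delta$. The constants in $O(\cdot)$, $\lesssim$ and $\sim$ do not depend on $\delta$. We write $A\lessapprox B$ if $A\le\delta^{-o(1)}B$, uniformly in all points, cubes, directions and scales involved, and $A\approx B$ if $A\lessapprox B\lessapprox A$. A statement proved for all sequences holds uniformly over families, since we may pick the worst member for each $\delta$.

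A \emph{discrete $\alpha$-measure} is a finitely supported measure $\mu$ with $|\mu|\le1$ and $\mu(B_r)\lessapprox r^\alpha$ for $r\ge\delta$. It is \emph{$w$-spread} if $w\approx1$ and there is $\rho\approx1$ with $\mu(H^{(\rho)})\le w$ for all hyperplanes $H$. We use these terms both in bounded subsets of $\R^n$ and in the real projective space $\PP^n$.

\subsection{Uniform measures}\label{ss:uniform}
For $a\in[0,1]$, let $\cD_a$ be the family of dyadic cubes with side length in $[\delta^a,2\delta^a)$. Let $\cD_a(y)$ be the one containing $y$, and $\cD_a(\nu)$ the family of those with positive $\nu$-measure. The next lemma is \cite[Corollary 3.5]{KS}, with the block length tending slowly to infinity.

\begin{lemma}\label{lem:uniform}
Let $\nu$ be a measure on $[0,1)^n$ with $|\nu|\le1$, and let $w\approx1$. Up to a set of measure at most $w$, the cube splits into sets $Y$ with $\nu(Y)\approx1$ and the following property. There is a nondecreasing $n$-Lipschitz function $g=g_Y$ on $[0,1]$, with $g(0)=0$, such that
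\[
 \nu_Y(Q)\approx\delta^{g(a)}\qquad(a\in[0,1],\ Q\in\cD_a(\nu_Y)).
\]
\end{lemma}

We call the measures $\nu_Y$ \emph{uniform}. When $n=d$, the \emph{profile} of $\nu_Y$ is $h(a)=g(a)-\alpha a$. To a profile we attach
\[
 k(a)=h(a)-2\e a,\qquad \rise(a,c)=h(c)-\min_{[a,c]}h,\qquad \drop(c,b)=k(c)-\min_{[c,b]}k .
\]
Note that $k(a)=g(a)-(d-\alpha)a$. If $\nu$ is a discrete $\alpha$-measure, then $h\ge-o(1)$.

\subsection{Ren's radial projection theorem}
We use the following case of \cite[Theorem 1.13]{Ren}, in which the parameter called $\varepsilon$ there equals $1$. It extends the planar theorem of \cite{OSW}.

\begin{theorem}[Ren]\label{thm:ren}
Let $n\ge m+1$ and $m-1<s<\alpha$. There are $N$ and $K_0$ with the following property. Let $\mu,\nu$ be measures of mass at most $1$ on the unit ball of $\R^n$, with supports at distance $\sim1$, such that $\mu(B_r),\nu(B_r)\le r^\alpha$ for all $r>0$. Let $r_0\le1$ and $K\ge K_0$. Call an $m$-plane $W$ \emph{heavy} if $(\mu+\nu)(W^{(r_0)})\ge1/K$, and let $A$ be the union of $W^{(r_0)}\times W^{(r_0)}$ over heavy $W$. Then there is a set $B$ with $(\mu\times\nu)(B)\lesssim1/K$ such that
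\[
 \nu\big(T\setminus(A\cup B)_x\big)\lesssim (K/r_0)^N r^s
\]
for every $x\in\supp\mu$ and every $r$-tube $T$ containing $x$.
\end{theorem}

\section{Projection estimates}\label{sec:proj}

\subsection{Measures close to a hyperplane}
The flat case follows from Kaufman's double counting argument \cite{Kaufman} and random slicing.

\begin{prop}\label{prop:flat}
Let $\sigma<1-\e$ and $C_0\ge1$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mu,\nu$ be measures of mass at most $1$ on $[0,1)^d$ with $\mu(B_r),\nu(B_r)\le C_0r^\alpha$, and let $H$ be a hyperplane. Suppose that $\nu$ is carried by $H^{(\delta)}$, and that $\mu$ is carried either by $H$ or by the complement of $H^{(\delta^\eta)}$. Then $(\mu\times\nu)(G_S)\le\delta^\eta$ for every $(\delta,\sigma)$-small $S$.
\end{prop}

\begin{proof}
Put $\beta=1-\e=\alpha-m+1$. After a rigid motion, $H=\{x_d=0\}$ and the supports are still bounded. Write $x=(x',x_d)$. We may treat the two half-spaces separately, so assume that $x_d\ge0$ on $\supp\mu$.

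Let $W$ be a uniformly random $m$-dimensional subspace of $H$, and let $W'$ be its orthogonal complement in $H$, of dimension $m-1$. Since $\alpha<m$, the potential
\[
 U_W(y)=\int\max\{\delta,|P_W(y-z)|\}^{-\alpha}\,d\nu(z)
\]
has expectation $O(\log(1/\delta))$ for $y\in H^{(\delta)}$. Let $\nu^W$ be the restriction of $\nu$ to $\{U_W\le L\}$. For $r\ge\delta$, its projection to $W$ gives mass $O(Lr^\alpha)$ to $r$-balls, and hence mass $O(Lr^\beta)$ to $r$-neighborhoods of hyperplanes of $W$.

The map $x\mapsto(P_{W'}x,|x-y|)$ sends $G_S^y\cap\supp\mu$ into $O(\delta^{1-m-\sigma})$ cubes of side $\delta$. By Cauchy--Schwarz,
\[
 \mu(G_S^y)^2\lesssim\delta^{1-m-\sigma}\,(\mu\times\mu)\big\{(x,z):|P_{W'}(x-z)|\lesssim\delta,\ \big||x-y|^2-|z-y|^2\big|\lesssim\delta\big\}.
\]
Fix $x,z$ and put $t=\max\{\delta,|x'-z'|\}$. The first condition has probability $O((\delta/t)^{m-1})$. When it holds, the second one reads $2P_Wy\cdot(x'-z')=|x|^2-|z|^2+O(\delta)$. This defines a set of $\nu^W$-measure $O(L(\delta/t)^\beta)$. It also forces $|x_d^2-z_d^2|\lesssim t$, so that $t\gtrsim\delta^\eta|x-z|$. Integrating in $x,z,y$ and $W$, we get
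\[
 \int\mu(G_S^y)^2\,d\nu(y)\lesssim\big(L\,\delta^{\beta-\sigma-\alpha\eta}+L^{-1}\big)\log(1/\delta).
\]
Take $L=\delta^{-(\beta-\sigma)/2}$ and $\eta$ small.
\end{proof}

\subsection{Thin tubes and thin planes}\label{ss:thin}

\begin{lemma}\label{lem:tubes}
Let $n\ge m+1$, and let $\mu,\nu$ be discrete $\alpha$-measures on $\PP^n$, with $\mu$ being $w$-spread. There is a set $G$ of pairs, whose complement has $(\mu\times\nu)$-measure $O(w)$, such that $\dist(x,y)\approx1$ on $G$ and
\[
 \nu(T\cap G_x)\lessapprox r^\alpha,\qquad \mu(T'\cap G^y)\lessapprox r^\alpha
\]
for all $r\ge\delta$ and all $r$-tubes $T\ni x$, $T'\ni y$.
\end{lemma}

\begin{proof}
By a diagonal argument, it is enough to obtain $r^s$ in place of $r^\alpha$ for each fixed $s\in(m-1,\alpha)$, with an exceptional set of measure at most $4w$. Spread each atom uniformly over a $\delta$-ball. It suffices to treat the smoothed measures, with an exceptional set of measure at most $2w$. Indeed, we can then keep the pairs of atoms for which at least half of the product of the two balls is kept, and recover the tube bounds by averaging.

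Discard the pairs at distance less than $t$, where $t\approx1$ is so small that they have measure at most $w/4$. Cover the remaining pairs by $\lessapprox1$ products of two balls whose radii are a small constant times their distance. For each product, pass to an affine chart and rescale so that the balls are $\sim1$ apart in the unit ball. Multiply the restricted measures by a number $\approx 1$, at most $1$, so that their Frostman constants are at most $1$. Now apply Theorem \ref{thm:ren} in both directions. If $K\approx1$ is large enough, the resulting sets $B$ have total measure at most $w/4$. For any $r_0\approx1$, the required tube bounds hold off these sets and off the sets $A$. After changing $r_0$ by a constant factor, the latter all lie in the set $A$ defined by the full measures $\mu,\nu$ on $\PP^n$. It remains to choose $r_0$ so that $(\mu\times\nu)(A)\le 3w/2$.

The $r$-neighborhood of an $(m-1)$-plane has $(\mu+\nu)$-mass $\lessapprox r^{1-\e}$. If two $m$-planes are at Hausdorff distance at least $u$, their $r$-neighborhoods meet inside the $O(r/u)$-neighborhood of an $(m-1)$-plane. Let $\rho$ be the width in the definition of $w$-spread. Choose $r_1\approx1$, $r_1\le\rho/2$, so that the $r_1$-neighborhoods of planes at distance at least $\rho/2$ meet in mass at most $w/(100K^2)$. Then choose $r_0\approx 1$, $r_0\le r_1/2$, so that the $r_0$-neighborhoods of planes at distance at least $r_1/2$ meet in mass at most $1/(100K^2)$.

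By inclusion--exclusion, a maximal $(r_1/2)$-separated family of heavy planes has at most $4K$ members. For every heavy $W$, the set $W^{(r_0)}$ lies in the $r_1$-neighborhood of a member. So, for $y$ outside a set of $\nu$-measure $w/2$, the section $A^y$ lies in the $\rho$-neighborhood of a single $m$-plane. For such $y$ we have $\mu(A^y)\le w$.
\end{proof}

For $y\in\R^d$ and $\mathbf x=(x_1,\dots,x_q)$, let $V(y,\mathbf x)$ be the span of the vectors $x_i-y$. A set $\cG$ of tuples $(y,\mathbf x)$ is \emph{$q$-thin} for $\mu$ if $|(x_1-y)\wedge\dots\wedge(x_q-y)|\approx1$ on $\cG$, and
\begin{equation}\label{eq:thin}
 \mu^q\{\mathbf x\in\cG_y:\dist(e,V(y,\mathbf x))\le r\}\lessapprox r^\alpha
\end{equation}
for every $y$, every unit vector $e$ and every $r\ge\delta$. Viewing $[0,1)^d$ inside $\PP^d$, Lemma \ref{lem:tubes} provides $1$-thin sets for both $\mu$ and $\nu$.

\begin{lemma}\label{lem:planes}
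Let $\mu,\nu$ be discrete $\alpha$-measures on $[0,1)^d$, with $\mu$ being $w$-spread. There is an $m$-thin set for $\mu$ whose complement has $(\nu\times\mu^m)$-measure $O(w)$.
\end{lemma}

\begin{proof}
We prove the following by induction on $q$. Let $n\ge m+q-1$, and let $\lambda$ be a $w$-spread discrete $\alpha$-measure on $\PP^n$, whose points we represent by unit vectors. After a set of $\lambda^q$-measure $O(w)$ is removed, all tuples satisfy $|v_1\wedge\dots\wedge v_q|\approx1$, and for each unit vector $e$ and $r\geq\delta$ the tuples whose span is within $r$ of $e$ have measure $\lessapprox r^\alpha$.

For $q=1$ this is the Frostman condition. For $q\ge2$ we have $n\ge m+1$, so Lemma \ref{lem:tubes} applies to $(\lambda,\lambda)$ and gives a set $G$. For each $v_1$, project $\lambda|_{G_{v_1}}$ to $\PP(v_1^\perp)$. The tube bound says that the image is a discrete $\alpha$-measure. It is $w$-spread, because neighborhoods of hyperplanes pull back into neighborhoods of hyperplanes. Apply the inductive hypothesis to it. The wedge bound follows, since $|P_{v_1^\perp}v_i|\approx1$ for $i\ge2$. The remaining tuples whose span is within $r$ of $e$ have measure
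\[
 \lessapprox\int\min\big\{1,(r/|P_{v_1^\perp}e|)^\alpha\big\}\,d\lambda(v_1)\lessapprox r^\alpha .
\]

Now let $G$ be given by Lemma \ref{lem:tubes} for $(\mu,\nu)$. For each $y$, the distribution of the direction of $x-y$ under $\mu|_{G^y}$ is a $w$-spread discrete $\alpha$-measure on $\PP^{d-1}$. Since $d-1=2m-1$, the claim applies to it with $q=m$.
\end{proof}

\subsection{Multilinear estimates for tubes and slabs}\label{ss:multi}
Let $\nu$ be uniform, with support of diameter less than $1$. Let $\mu$ have mass at most $1$, and suppose that $|x-y|\sim1$ for all $x\in\supp\mu$, $y\in\supp\nu$. For such a pair put $\theta=(y-x)/|y-x|$ and $Q=\cD_c(y)$. We consider three conditions on $\nu$ at $y$:
\begin{align}
 \nu\big(B(y,\delta^a)\cap(y+\R\theta)^{(\delta^c)}\big)&\lessapprox\delta^{g(c)-\rise(a,c)/q} &&(0\le a\le c\le1),\tag{$\mathrm T_q$}\\
 \nu_Q\big\{z:\big||x-z|-|x-y|\big|\le\delta^b\big\}&\lessapprox\delta^{b-c-\drop(c,b)/q}&&(b/2\le c\le b\le1),\tag{$\mathrm P_q$}\\
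 (\nu_Q\times\nu_Q)\{|\theta\cdot(z-z')|\le\delta^b\}&\lessapprox\delta^{b-c-\drop(c,b)}&&(0\le c\le b\le1).\tag{S}
\end{align}

\begin{lemma}\label{lem:multi}
Let $\cG$ be $q$-thin for $\mu$, and let $\zeta>0$ and $w\approx1$. Fix one of the three inequalities, with $q=1$ in the case of \textup{(S)}, and fix its two scales. Call $(x,y)$ \emph{bad} if the left side exceeds $\delta^{-\zeta}$ times the right side. Then, for all small $\delta$,
\[
 (\nu\times\mu^q)\{(y,\mathbf x)\in\cG:\ (x_i,y)\text{ is bad for every }i\}\le w .
\]
\end{lemma}

\begin{proof}
Suppose that this fails along a subsequence. Write $V=V(y,\mathbf x)$.

\emph{Tubes.} Let $\Pi(y,\mathbf x)=B(y,C\delta^a)\cap(y+V)^{(C\delta^c)}$, with $C$ a large constant. By \eqref{eq:thin},
\[
 \int_{\cG_y}\nu(\Pi(y,\mathbf x))\,d\mu^q(\mathbf x)\lessapprox\int_{B(y,C\delta^a)}\min\Big\{1,\frac{\delta^{c}}{|y-z|}\Big\}^\alpha d\nu(z)\lessapprox\delta^{g(c)-\rise(a,c)}.
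\]
By Markov's inequality and Fubini, there are $\mathbf x$ and a set $Y_0\subset\supp\nu$ with $\nu(Y_0)\approx1$ such that, for $y\in Y_0$, the tuple $(y,\mathbf x)$ is in $\cG$, every $(x_i,y)$ is bad, and $\nu(\Pi(y,\mathbf x))\lessapprox\delta^{g(c)-\rise(a,c)}$.

Put $M=\delta^{-\rise(a,c)/q-\zeta}$. For each $i$, divide space into cells of angular size $\delta^c$ and radial length $\delta^a$ in polar coordinates about $x_i$. By badness, only $O(M^{-1}\delta^{-g(c)})$ cells meet $Y_0$. Discarding light cells for $i=1,\dots,q$ in turn, we get sets $Y_0\supset Y_1\supset\dots\supset Y_q\ne\emptyset$ such that the $x_i$-cell of each point of $Y_i$ meets $Y_{i-1}$ in mass $\gtrapprox M\delta^{g(c)}$. So for each $y\in Y_i$ there are $\gtrapprox M$ numbers $t_i\sim1$, pairwise $\delta^c$-separated and with $|t_i-1|\lesssim\delta^a$, such that $x_i+t_i(y-x_i)$ is within $O(\delta^c)$ of $Y_{i-1}$.

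Start at a point $y\in Y_q$ and make such a step for $i=q,\dots,1$. We obtain $\gtrapprox M^q$ vectors $(t_1,\dots,t_q)$, pairwise $\delta^c$-separated, for which the point
\[
 y+\sum_{i=1}^q t_1\cdots t_{i-1}(1-t_i)(x_i-y)
\]
is within $O(\delta^c)$ of $\supp\nu$. The coefficients are a bi-Lipschitz function of $(t_1,\dots,t_q)$, so by the wedge bound these points are $\gtrapprox\delta^c$ apart. Hence $\Pi(y,\mathbf x)$ contains $\gtrapprox M^q$ cubes of $\cD_c(\nu)$. This gives $\nu(\Pi(y,\mathbf x))\gtrapprox\delta^{g(c)-\rise(a,c)-q\zeta}$, a contradiction.

\emph{Slabs.} Let $\mathcal E(y,\mathbf x)=(\nu_Q\times\nu_Q)\{|P_V(z-z')|\le\delta^b\}$, where $Q=\cD_c(y)$. Let $\lambda$ be $\nu_Q$ rescaled to the unit cube, and put $R=\delta^{c-b}$. By Plancherel on $V$, and because $\lambda$ has bounded support,
\[
 \mathcal E(y,\mathbf x)\lesssim R^{-q}\int_{V\cap B(0,R)}|\widehat\lambda|^2\lesssim R^{-q}\Big(1+\int_{|\xi|\le2R}|\widehat\lambda(\xi)|^2(1+\dist(\xi,V))^{-2d}\,d\xi\Big).
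\]
By \eqref{eq:thin}, the last weight has integral $\lessapprox(1+|\xi|)^{-\alpha}$ over $\mathbf x\in\cG_y$. For $t\in[c,b]$, uniformity gives $\int_{|\xi|\le2\delta^{c-t}}|\widehat\lambda|^2\lessapprox\delta^{-d(t-c)+g(t)-g(c)}$. Summing over dyadic values of $|\xi|$, we find
\begin{equation}\label{eq:slabavg}
 \int_{\cG_y}\mathcal E(y,\mathbf x)\,d\mu^q(\mathbf x)\lessapprox\delta^{q(b-c)-\drop(c,b)}.
\end{equation}
For (S), the case $q=1$ of \eqref{eq:slabavg} and Markov's inequality give a contradiction.

For ($\mathrm P_q$), we find as before a tuple $\mathbf x$, a cube $Q$ and a set $Y\subset Q$ with $\nu_Q(Y)\approx1$ such that, for $y\in Y$, the tuple $(y,\mathbf x)$ is in $\cG$, every $(x_i,y)$ is bad, and $\mathcal E(y,\mathbf x)\lessapprox\delta^{q(b-c)-\drop(c,b)}$. By badness, the distances from $x_i$ to $Y$ lie in $O(K)$ intervals of length $\delta^b$, where $K=\delta^{c-b+\drop(c,b)/q+\zeta}$. Fix $y\in Y$. On $Q$, the function $|x_i-\cdot|$ differs from its linearization at $y$ by $O(\delta^{2c})=O(\delta^b)$. By the wedge bound, $P_VY$ is then covered by $\lessapprox K^q$ sets of diameter $\delta^b$. Cauchy--Schwarz gives $\mathcal E(y,\mathbf x)\gtrapprox K^{-q}$, a contradiction.
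\end{proof}

\section{A Fourier estimate below the threshold}\label{sec:fourier}

\subsection{Statement}
For a profile $h$, an integer $q\ge1$ and $0\le a\le b/2$, put
\begin{equation}\label{eq:M}
 M(a,b)=\frac{h(a)}{q}-\min_{[a,b]}h-\min_{[a,b]}k .
\end{equation}

\begin{prop}\label{prop:fourier}
Let $\nu_1,\nu_2$ be uniform measures whose profiles $h_1,h_2\ge0$ do not depend on $\delta$. Suppose that their supports are at distance $\sim 1$ and lie in a set of diameter less than $1$. Let $G$ be a set of pairs $(y_1,y_2)$ such that $\nu_i$ satisfies $(\mathrm T_{q_i})$ and \textup{(S)} at $y_i$ in the direction of $y_1-y_2$, for $i=1,2$. Let $b_0\in(0,1]$, $a_1,a_2\in[0,b_0/2]$ and $\zeta>0$.

Then there are $\tau\in(0,b_0)$ and measures $\lambda$ of mass $O(1)$ that dominate the image of $(\nu_1\times\nu_2)|_G$ under the distance map and satisfy
\[
 \int_{\delta^{\tau-b_0}\le|r|\le\delta^{-b_0}}|\widehat\lambda(r)|^2\,dr\lessapprox\delta^{-(M_1(a_1,b_0)+M_2(a_2,b_0))/2-\zeta}.
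\]
Here $M_i$ is given by \eqref{eq:M} for $h_i$ and $q_i$.
\end{prop}

\subsection{Two quantities}
Let $N$ be a large integer. Put $\tau=b_0/N^2$, $\tau_1=N\tau$ and $\Lambda=\tau\Z\cap[0,b_0]$. In the rest of this section $a,b,c$ belong to $\Lambda$, and $a<b$. We work with one of the measures $\nu=\nu_i$ and omit the index. For a cube $Q$, let $\Theta_Q$ be the set of vectors $\pm(y_1-y_2)/|y_1-y_2|$ with $(y_1,y_2)\in G$ and $y_i\in Q$.

A \emph{type} is a function $s$ from a subset of $\Lambda$ to $\Lambda$. We write $\bar s$ for its maximum, with $\bar s=0$ if the domain is empty. A \emph{symbol of type $s$} is a function
\[
 \chi(y,\theta)=f(y)\prod_c\chi_{c,\cD_c(y)}(\theta),\qquad \theta\in S^{d-1},
\]
where $c$ runs over the domain of $s$ and $|f|\le1$. Each $\chi_{c,Q}$ must be supported within $O(\delta^{s(c)})$ of $\Theta_Q$, with derivatives of order $l$ bounded by $O_l(\delta^{-ls(c)})$ for all $l\ge0$. Put
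\[
 F_Q(r,\theta)=\int_Qe^{ir\theta\cdot y}\chi(y,\theta)\,d\nu(y),\qquad S_a^\chi(r)=\sum_{Q\in\cD_a}\int_{S^{d-1}}|F_Q(r,\theta)|^2\,d\theta .
\]
The first quantity is a localized Mattila integral,
\begin{equation}\label{eq:J}
 \int_R^{2R}S_a^\chi(r)^2\,r^{d-1}\,dr,\qquad\text{where }\delta^{\tau-b}\lesssim R\lesssim\delta^{-b}.
\end{equation}

For a pair $(y,y')$ write $u=y-y'$ and $\hat u=u/|u|$. The pair is \emph{$(a,s)$-admissible} if $\delta^{a+\tau}\lesssim|u|\lesssim\delta^a$ and, for every $c$ in the domain of $s$, the vector $\hat u$ is within $O(\delta^{s(c)})$ of both $\Theta_{\cD_c(y)}$ and $\Theta_{\cD_c(y')}$. Restrict $|u|^{-(d-1)/2}\,d\nu(y)\,d\nu(y')$ to admissible pairs, and let $\lambda_{a,s}$ be its image under $(y,y')\mapsto|u|$. The second quantity is
\begin{equation}\label{eq:N}
 \delta^{-b}(\lambda_{a,s}\times\lambda_{a,s})\{|t-t'|\le\delta^b\}\sim\int_{|r|\le\delta^{-b}}|\widehat{\lambda_{a,s}}(r)|^2\,dr .
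\end{equation}
By positivity, \eqref{eq:N} also bounds $\int_{|r|\lesssim\delta^{-b}}|\widehat\lambda|^2$, up to a constant, for any complex measure $\lambda$ whose variation is $\lesssim\lambda_{a,s}$.

The \emph{exponent} of a quantity $A$ is $\limsup\log A/\log(1/\delta)$. Let $\sj_s(a,b)$ and $\sn_s(a,b)$ be the suprema of the exponents of \eqref{eq:J} and \eqref{eq:N}, over all choices of the symbols, of $R$ and of the implicit constants.

We use three simple facts. First, $\sn_s(a,b)$ can only grow when $s$ is decreased or restricted. Second, on a cube of $\cD_a$ the factors of a symbol with $c\le a$ are bounded functions of $\theta$ alone. So $\sj_s(a,b)$ can only grow when these indices are removed.

Third, let $\kappa\in C_c^\infty(\R^d)$, $\rho\lesssim\delta^a$ and $|\varsigma|\le1$. For any collection of pairs of cubes $Q,Q'\in\cD_a$,
\begin{multline}\label{eq:sep}
 \Big|\sum_{Q,Q'}\int\varsigma(\theta)\iint_{Q\times Q'}\kappa(u/\rho)e^{ir\theta\cdot u}\chi(y,\theta)\overline{\chi'(y',\theta)}\,d\nu(y)\,d\nu(y')\,d\theta\Big|\\
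 \lesssim\int|\widehat\kappa(\xi)|\,\big(S_a^{\chi_\xi}(r)S_a^{\chi'_\xi}(r)\big)^{1/2}d\xi,
\end{multline}
where $\chi_\xi=e^{i\xi\cdot y/\rho}\chi$ is again a symbol. To see this, keep only the pairs of cubes at distance $O(\delta^a)$, expand $\kappa$ as a Fourier integral, and apply Cauchy--Schwarz.

\subsection{The basic inequalities}

\begin{lemma}\label{lem:convert}
If $2\bar s\le b-a-3\tau$, then
\begin{align}
 \sj_s(a,b)&\le\max\{\sn_s(a,b),\ \sj_s(a+\tau,b)\},\label{eq:jn}\\
 \sn_s(a,b)&\le\max\{\sn_s(a,b-\tau),\ \sj_s(a,b)\}.\label{eq:nj}
\end{align}
\end{lemma}

\begin{proof}
Let $r\sim R$, $\delta^{a+\tau}\lesssim|u|\lesssim1$ and $z=1/(r|u|)$. Then $z\delta^{-2\bar s}\lesssim\delta^\tau$. Let $v$ be a function on the sphere with derivatives of order $l$ bounded by $O_l(\delta^{-l\bar s})$. For any $K$, stationary phase \cite[Theorem 7.7.5]{Hormander} gives
\begin{equation}\label{eq:sp}
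 \int e^{ir\theta\cdot u}v(\theta)\,d\theta=z^{(d-1)/2}\sum_\pm e^{\pm ir|u|}\sum_{l<l_0}z^l(L_l^\pm v)(\pm\hat u)+O(\delta^K)
\end{equation}
once $l_0$ is large enough. By rotation invariance, $L_l^\pm$ is a polynomial of degree at most $l$ in the spherical Laplacian, and $L_0^\pm$ is a nonzero constant.

To prove \eqref{eq:jn}, expand the square in $S_a^\chi$ as an integral over pairs $(y,y')$. Split it using a smooth cutoff $\kappa(u/\delta^{a+\tau})$, with $\kappa=1$ near $0$. By \eqref{eq:sep} for cubes of $\cD_{a+\tau}$ and Minkowski's inequality, the close pairs contribute at most the exponent $\sj_s(a+\tau,b)$. For the other pairs, apply \eqref{eq:sp} with $v=\chi(y,\cdot)\overline{\chi(y',\cdot)}$. The main terms vanish unless the pair is admissible. They form a finite sum of expressions $r^{-(d-1)/2}(R/r)^l\,\widehat\lambda(\pm r)$, where each $\lambda$ is independent of $r$ and has variation $\lesssim\lambda_{a,s}$. These contribute at most $\sn_s(a,b)$.

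For \eqref{eq:nj} we reverse the expansion. Let $\kappa\in C_c^\infty(\R^d\setminus\{0\})$ be supported in a narrow cone. Let $\varsigma$ be a smooth cutoff on the sphere, equal to $1$ near this cone and to $0$ near the opposite one. Let $\sum z^l\widetilde L_l$ be the formal inverse of $\sum z^lL_l^+$. For $u$ in the cone, \eqref{eq:sp} yields, for any $K$ and large $l_0$,
\[
 z^{(d-1)/2}e^{ir|u|}v(\hat u)=\sum_{l<l_0}z^l\int e^{ir\theta\cdot u}\varsigma(\theta)\,\widetilde L_lv(\theta)\,d\theta+O(\delta^K).
\]
Take $v=\chi(y,\cdot)\chi'(y',\cdot)$. The Laplacian is a sum of squares of rotation fields. So, by the Leibniz rule, $\delta^{2l\bar s}\widetilde L_lv$ is a finite sum of products of two symbols of the same types as $\chi$ and $\chi'$. Let $\delta^{a+\tau}\lesssim\rho\lesssim\delta^a$. We absorb the powers of $|u|/\rho$ into $\kappa$, and apply \eqref{eq:sep} and then Cauchy--Schwarz in $r$. It follows that
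\begin{equation}\label{eq:mattila}
 \int_R^{2R}\Big|\iint e^{ir|u|}\,|u|^{-(d-1)/2}\kappa(u/\rho)\chi(y,\hat u)\chi'(y',\hat u)\,d\nu(y)\,d\nu(y')\Big|^2dr
\end{equation}
has exponent at most the average of the numbers $\sj(a,b)$ for the types of $\chi$ and $\chi'$. The same proof applies when $y$ and $y'$ are taken from the two different measures $\nu_1,\nu_2$.

Finally, majorize the indicator of the admissible pairs by $O(\log(1/\delta))$ functions $\kappa(u/\rho)\chi(y,\hat u)\chi(y',\hat u)$, with $\kappa\ge0$ as above and $\chi\ge0$ a symbol of type $s$. They are supported on pairs that are admissible with larger constants. For the corresponding distance measures, the frequencies $|r|\le\delta^{\tau-b}$ contribute at most $\sn_s(a,b-\tau)$. By \eqref{eq:mattila}, the remaining frequencies $|r|\le\delta^{-b}$ contribute at most $\sj_s(a,b)$.
\end{proof}

The next lemma raises $a$, and the one after it lowers $b$.

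\begin{lemma}\label{lem:ascent}
Let $c\in(a,b)$ be in the domain of $s$, and suppose that $\max\{\bar s,c-a\}\le b-c-2\tau$. Then
\[
 \sj_s(a,b)\le\sj_s(c,b)+\rise(a,c)/q+O_d\big((c-a-s(c))_+\big).
\]
\end{lemma}

\begin{proof}
Write $F_Q=\sum F_P$ over the cubes $P\in\cD_c(\nu)$ inside $Q$. For $P,P'\subset Q$, let $v$ be the difference of their centers. In $\int F_P\overline{F_{P'}}\,d\theta$, insert a smooth cutoff to the region $|P_{\theta^\perp}v|\lesssim\delta^c$. Outside this region the phase has gradient $\gtrsim R\delta^c$, and each integration by parts in $\theta$ gains
\[
 \max\{\delta^{-\bar s},\delta^{a-c}\}/(R\delta^c)\lesssim\delta^\tau .
\]
So the cutoff changes $S_a^\chi$ by less than any power of $\delta$.

Now square the sum, and integrate against a smooth majorant of $r^{d-1}\mathbf 1_{[R,2R]}$. We get terms $F_{P_1}\overline{F_{P_1'}}(r,\theta_1)\,F_{P_2}\overline{F_{P_2'}}(r,\theta_2)$. The symbols do not depend on $r$, and $R\delta^c\gtrsim\delta^{-\tau}$. Hence, after integration in $r$, only the terms with
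\[
 |P_{\theta_1^\perp}v_1|,\quad|P_{\theta_2^\perp}v_2|,\quad|\theta_1\cdot v_1+\theta_2\cdot v_2|\ \lesssim\ \delta^c
\]
matter. This relation is symmetric in $(P_1,P_2)$ and $(P_1',P_2')$. Bound each term by $|F_{P_1}F_{P_2}|^2+|F_{P_1'}F_{P_2'}|^2$.

It remains to count the pairs $(P_1',P_2')$ related to given $\theta_1,\theta_2,P_1,P_2$ with $F_{P_1}(r,\theta_1)\ne0$. The cube $P_1'$ leaves $O(1)$ choices for $P_2'$. The direction $\theta_1$ is within $O(\delta^{s(c)})$ of some $\theta\in\Theta_{P_1}$, for which ($\mathrm T_q$) holds at a point of $P_1$. So $P_1'$ lies in a tube through this point, in direction $\theta$, of length $O(\delta^a)$ and radius $O(\delta^c+\delta^{a+s(c)})$. By ($\mathrm T_q$), uniformity and the Lipschitz property of $g$, the number of such cubes has exponent at most $\rise(a,c)/q+O_d((c-a-s(c))_+)$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $c\in(a+\tau,b)$ be in the domain of $s$. Let $s'$ be a type defined on some of the indices of $s$ below $c$, with $s'\le s$ and $\bar s'\le c-a-\tau$. Then
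\[
 \sn_s(a,b)\le\sn_{s'}(a,c)+\drop(c,b)+p,\qquad p=\max\{0,\ b-c-s(c),\ a+b+\tau-2c\}.
\]
\end{lemma}

\begin{proof}
Let $P,P'\in\cD_c(\nu)$ contain an $(a,s)$-admissible pair, with direction $\theta$. All pairs in $P\times P'$ have direction within $O(\delta^{c-a-\tau})$ of $\theta$. So they are $(a,s')$-admissible, and they satisfy $|y-y'|=\theta\cdot(y-y')+O(\delta^{b-p})$. For an interval $I$ of length $2\delta^b$, Cauchy--Schwarz gives
\[
 (\nu_P\times\nu_{P'})\{|y-y'|\in I\}\lesssim\max_{Q\in\{P,P'\}}(\nu_Q\times\nu_Q)\{|\theta\cdot(z-z')|\le\delta^{b-p}\}.
\]
Replacing $\theta$ by a nearby element of $\Theta_Q$ changes $\theta\cdot(z-z')$ by $O(\delta^{c+s(c)})=O(\delta^{b-p})$. By (S), the right side is therefore $\lessapprox\delta^{b-c-\drop(c,b)-p}$. Summing over $P,P'$, we obtain
\[
 \lambda_{a,s}(I)\lessapprox\delta^{b-c-\drop(c,b)-p}\,\lambda_{a,s'}\big(I^{(O(\delta^c))}\big).
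\]
Take $I=[t-\delta^b,t+\delta^b]$ and integrate in $t$ against $\lambda_{a,s}\le\lambda_{a,s'}$.
\end{proof}

\subsection{The induction}
Let $\ell(c)$ be the largest $r\in\Lambda\cap[0,c]$ such that $h\ge h(c)$ on $\Lambda\cap[c-r,c]$. Define a type on $\Lambda\cap(a,b)$ by
\[
 s_{a,b}(c)=\max\big\{\tau_1,\ \min\{\ell(c),c-a,b-c\}-2\tau\big\}.
\]
It can only decrease when $[a,b]$ shrinks. Put $\sn(a,b)=\sn_{s_{a,b}}(a,b)$. Let $\sj(a,b)$ be the maximum of $\sj_s(a,b)$ over the types on $\Lambda\cap(a,b)$ with $s_{a,b}\le s\le s_{0,b}$.

\begin{lemma}\label{lem:induction}
We have $\sj(a,b)\le-\min_{[a,b]}h-\min_{[a,b]}k+o_{N\to\infty}(1)$, uniformly in $a$ and $b$.
\end{lemma}

\begin{proof}
Let $\bar h$ be the piecewise linear interpolation of $h$ on $\Lambda$. With $C=C(d)$ large, put
\[
 \omega(t)=\int_0^t\big(|h'-\bar h'|+C/N\big),\qquad V(a,b)=\min\{h(i)+k(j):\ i,j\in\Lambda,\ a\le i<j\le b\}.
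\]
By Lebesgue differentiation, $\omega(b_0)\to0$ as $N\to\infty$. Restricting the minimum in $\rise$ or $\drop$ to points of $\Lambda$ changes it by at most the integral of $|h'-\bar h'|$ over the interval concerned. We show by induction on $b-a$ that
\[
 \sn(a,b),\ \sj(a,b)\ \le\ \Psi(a,b):=-V(a,b)+\omega(b)-\omega(a)+C\tau_1 .
\]
Note that $\Psi$ can only decrease when $[a,b]$ shrinks.

Taking absolute values bounds both exponents by $db-2g(a)=-h(a)-k(a)+d(b-a)$. This proves the claim if $b-a\le10\tau_1$. So assume that $b-a>10\tau_1$.

\emph{The bound for $\sn(a,b)$.} Let $s=s_{a,b}$, so that $\bar s\le(b-a)/2-2\tau$. Let $c$ minimize $h$ on $\Lambda\cap(a,b)$. Then $\ell(c)\ge c-a-\tau$.

Suppose first that $c-a\le b-c-2\tau$. Then \eqref{eq:nj} and Lemma \ref{lem:ascent} apply. The number $(c-a-s(c))_+$ is at most $3\tau$, and it vanishes unless $c-a>\tau_1$. So it is at most $3(c-a)/N$, and
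\[
 \sn(a,b)\le\max\big\{\sn(a,b-\tau),\ \sj(c,b)+(h(c)-h(a))_++\omega(c)-\omega(a)\big\}.
\]
If $(i,j)$ attains $V(c,b)$, then $h(i)\ge h(c)$. Comparing with the pairs $(i,j)$ and $(a,j)$, we get $V(a,b)\le V(c,b)-(h(c)-h(a))_+$. By induction, $\sn(a,b)\le\Psi(a,b)$.

Otherwise $b-c\le c-a+\tau$. Then $c-a\ge4\tau_1$, and Lemma \ref{lem:descent} applies with $s'=s_{a,c}$. The number $p$ is at most $4\tau$, and it vanishes unless $b-c>\tau_1$. If $j^*$ minimizes $k$ on $\Lambda\cap[c,b]$, we obtain
\[
 \sn(a,b)\le\sn(a,c)+k(c)-k(j^*)+\omega(b)-\omega(c).
\]
If $(i,j)$ attains $V(a,c)$, then $h(j)\ge h(c)$ and $j\le c$, so $k(j)\ge k(c)$. Comparing with $(i,j^*)$, we get $V(a,b)\le V(a,c)-k(c)+k(j^*)$. Again $\sn(a,b)\le\Psi(a,b)$.

\emph{The bound for $\sj(a,b)$.} Let $s_{a,b}\le s\le s_{0,b}$. If $2\bar s\le b-a-3\tau$, then \eqref{eq:jn} gives
\[
 \sj_s(a,b)\le\max\{\sn(a,b),\sj(a+\tau,b)\}\le\Psi(a,b).
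\]
Otherwise $2\bar s\ge b-a-2\tau>2\tau_1$. Choose $c$ with $s(c)=\bar s$. Then $\bar s\le\min\{\ell(c),b-c\}-2\tau$, and hence $c-a\le\bar s\le\ell(c)$. So $c$ minimizes $h$ on $\Lambda\cap[a,c]$, and Lemma \ref{lem:ascent} applies with no error term. It gives $\sj_s(a,b)\le\sj(c,b)+\omega(c)-\omega(a)\le\Psi(a,b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
At a cost $O(\tau)$ in $M_i$, we may assume that $a_i\in\Lambda$ and $0<a_i\le b_0/2-2\tau$. For the measure $\nu_i$, extend the type $s_{a_i,b_0}$ to a type $s$ by setting $s(a_i)=a_i$. Then $\bar s\le b_0/2-2\tau$. Since $h\ge0=h(0)$, we have $\rise(0,a_i)=h(a_i)$. Lemmas \ref{lem:ascent} and \ref{lem:induction} give
\[
 \sj_s(0,b_0)\le h(a_i)/q_i+\sj(a_i,b_0)\le M_i(a_i,b_0)+\zeta
\]
if $N$ is large. Choose a symbol $\chi_i\ge0$ of this type, with $f=1$, whose factors equal $1$ on the sets $\Theta_Q$. Let $\lambda$ be the image under the distance map of
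\[
 |u|^{-(d-1)/2}\chi_1(y_1,\hat u)\chi_2(y_2,\hat u)\,d\nu_1(y_1)\,d\nu_2(y_2),\qquad u=y_1-y_2 .
\]
The density is bounded, and it is at least $1$ on $G$. After a finite partition of unity in $u$, the required estimate is the bound for \eqref{eq:mattila} with $a=0$ and $\rho=1$, summed over dyadic $R$.
\end{proof}

\section{Distance set estimates}\label{sec:dist}

\subsection{A combinatorial estimate}

\begin{lemma}\label{lem:comb}
Let $h_1,h_2\ge0$ be profiles, and put $q_1=1$, $q_2=m$. Let $D$ be a nondecreasing $1$-Lipschitz function on $[0,1]$ with $D(0)=0$. Call $b>0$ a \emph{record} if $D(c)<D(b)$ for all $c<b$. Suppose that
\begin{enumerate}[\upshape(a)]
\item $D(b)-D(c)\le\drop_i(c,b)/q_i$ for $i=1,2$ and $b/2\le c\le b\le1$;
\item $2D(b)\le M_1(a_1,b)+M_2(a_2,b)$ for every record $b$ and all $a_1,a_2\in[0,b/2]$.
\end{enumerate}
Then $D(1)\le\gamma_m\e$.
\end{lemma}

\begin{proof}
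Let $b$ be a record. If $k_i$ attained its minimum over $[b/2,b]$ at some $c<b$, then (a) would give $D(c)=D(b)$. So the minimum is $k_i(b)$, and
\[
 z_i:=\min_{[b/2,b]}h_i\ge k_i(b)+\e b .
\]
Let $a_i$ be the last point of $[0,b/2]$ at which $h_i\le z_i$. Then $h_i(a_i)=z_i=\min_{[a_i,b]}h_i$. On $[a_i,b/2]$ we have $k_i\ge z_i-\e b\ge k_i(b)$. Hence $M_i(a_i,b)=-(1-1/q_i)z_i-k_i(b)$, and (b) gives
\[
 2D(b)\le-k_1(b)-\Big(2-\frac1m\Big)k_2(b)-\Big(1-\frac1m\Big)\e b .
\]
Since $h_1\ge0$, we have $\e b\ge-k_1(b)/2$. So, at every record,
\begin{equation}\label{eq:record}
 2D(b)\le-\frac{m+1}{2m}\,k_1(b)-\frac{2m-1}{m}\,k_2(b).
\end{equation}

Let $\gamma=\sup_{t>0}D(t)/t$, which we may assume positive. Given a small $\iota>0$, choose $T$ with $D(T)\ge(1-\iota)\gamma T$. Let $b$ be the first point with $D(b)=(1+\iota)\gamma T/2$. Then $b$ is a record and $T/2<b<T$. Since $k_i\ge-2\e T$ on $[0,T]$, condition (a) on $[b,T]$ gives
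\[
 -k_i(b)\le2\e T-q_i\,(D(T)-D(b))\le 2\e T-q_i(1-3\iota)\gamma T/2 .
\]
Insert this into \eqref{eq:record}, divide by $T$ and let $\iota\to0$. The result is
\[
 \gamma\le\frac{m+1}{2m}\Big(2\e-\frac\gamma2\Big)+\frac{2m-1}{m}\Big(2\e-\frac{m\gamma}2\Big),
\]
which is equivalent to $\gamma\le\gamma_m\e$.
\end{proof}

\subsection{Spread measures}

\begin{prop}\label{prop:spread}
Let $\sigma<1-\gamma_m\e$ and $C_0\ge1$. There are $\eta,C>0$ such that the following holds for small $\delta$. Let $\mu,\nu$ be measures of mass at most $1$ on $[0,1/(2d)]^d$, with supports at distance at least $1/C_0$, such that $\mu(B_r),\nu(B_r)\le C_0r^\alpha$. If $\mu(H^{(\delta^\eta)})\le w$ for all hyperplanes $H$, and $S$ is $(\delta,\sigma)$-small, then
\[
 (\mu\times\nu)(G_S)\le Cw^{1/m}|\nu|+\delta^\eta .
\]
\end{prop}

\begin{proof}
\emph{Setup.} Suppose not. For each $n$ take a counterexample with $\eta=1/n$, $C=n$ and $\delta\le n^{-n}$. Then $|\nu|\ge\delta^{1/n}$. Normalize $\nu$ to have mass $1$, and increase $w$ until $(\mu\times\nu)(G_S)=nw^{1/m}$. Then $w\approx1$. Move the mass of each cube of $\cD_1$ to a single point of the support in that cube, and replace $S$ by its $O(\delta)$-neighborhood. Now $\mu,\nu$ are discrete $\alpha$-measures, $\mu$ is $w$-spread, and $(\mu\times\nu)(G_S)\ge nw^{1/m}$.

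\emph{Removing bad pairs.} Split $\mu$ and $\nu$ into uniform pieces by Lemma \ref{lem:uniform}. We want to keep the pairs $(x,y)$ for which
\begin{equation}\label{eq:good}
\begin{aligned}
 &\text{the piece of $\mu$ containing $x$ satisfies $(\mathrm T_1)$, $(\mathrm P_1)$, (S) at $x$, and}\\
 &\text{the piece of $\nu$ containing $y$ satisfies $(\mathrm T_m)$, $(\mathrm P_m)$, (S) at $y$.}
\end{aligned}
\end{equation}
Fix $\zeta>0$, one of these six conditions and a pair of scales. Let $B$ be the set of pairs that are bad in the sense of Lemma \ref{lem:multi}. For $(\mathrm T_m)$ or $(\mathrm P_m)$, apply that lemma to each piece of $\nu$, with the set $\cG$ of Lemma \ref{lem:planes}. By Jensen's inequality,
\[
 (\mu\times\nu)(B)^m\le(\nu\times\mu^m)\{(y,\mathbf x):(x_i,y)\in B\text{ for all }i\}=O(w).
\]
For the other four conditions, Lemmas \ref{lem:tubes} and \ref{lem:multi} give $(\mu\times\nu)(B)=O(w)$.

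Do this for all scales in $\zeta\Z$. By monotonicity and the Lipschitz property of the profiles, the conditions then hold at all scales up to a factor $\delta^{-O(\zeta)}$, outside a set of measure $O_\zeta(w^{1/m})$. Let $\zeta\to0$ slowly enough that this set takes up at most half of the measure of $G_S$. By averaging, we find uniform pieces $\nu_1$ of $\mu$ and $\nu_2$ of $\nu$, and a set $G\subset G_S$ of pairs satisfying \eqref{eq:good}, with $(\nu_1\times\nu_2)(G)\approx1$.

Let $\lambda_G$ and $\lambda_*$ be the images of $(\nu_1\times\nu_2)|_G$ and $\nu_1\times\nu_2$ under the distance map. Lemma \ref{lem:uniform} gives a set $Z\subset\supp\lambda_G$ with $\lambda_G(Z)\approx1$, on which $\lambda_G$ is uniform. Write its function $g_Z$ as $t-D(t)$. Passing to a subsequence and taking uniform limits, we may assume that $D$ and the profiles $h_1,h_2$ of $\nu_1,\nu_2$ do not depend on $\delta$. Then $h_1,h_2\ge0$, and $D$ is nondecreasing and $1$-Lipschitz.

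Let $\mathcal Z_b$ be the family of intervals of $\cD_b$ that meet $Z$. It has $\approx\delta^{D(b)-b}$ members. For $c\le b$, any interval of length $O(\delta^c)$ meets $\lessapprox\delta^{c-b+D(b)-D(c)}$ of them. Since $Z\subset S$, we have $D(1)\ge1-\sigma>\gamma_m\e$. We reach a contradiction by checking the hypotheses of Lemma \ref{lem:comb}.

\emph{Hypothesis} (a). Let $I\in\mathcal Z_b$ and $b/2\le c\le b$. Fix $x$ and a cube $Q\in\cD_c(\nu_2)$. By $(\mathrm P_m)$, the set of $y\in Q$ with $(x,y)\in G$ and $|x-y|\in I$ has $\nu_2$-measure $\lessapprox\delta^{b-c-\drop_2(c,b)/m}\nu_2(Q)$. If this set is nonempty, all distances from $x$ to $Q$ lie in $I^{(O(\delta^c))}$. The same holds with the two measures exchanged. So for $i=1,2$,
\[
 1\lessapprox\sum_{I\in\mathcal Z_b}\lambda_G(I)\lessapprox\delta^{b-c-\drop_i(c,b)/q_i}\sum_{I\in\mathcal Z_b}\lambda_*\big(I^{(O(\delta^c))}\big)\lessapprox\delta^{D(b)-D(c)-\drop_i(c,b)/q_i}.
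\]

\emph{Hypothesis} (b). Let $b$ be a record and $\zeta>0$. Take $\tau$ and $\lambda\ge\lambda_G$ from Proposition \ref{prop:fourier}, with $b_0=b$. Let $\varphi\ge\mathbf 1_{[-1,1]}$ be a Schwartz function with spectrum in $[-1,1]$, and put
\[
 f(t)=\sum_{I\in\mathcal Z_b}\varphi\big((t-t_I)/\delta^b\big),
\]
where $t_I$ is the center of $I$. Then $\int f\,d\lambda\gtrapprox1$ and $\|f\|_2^2\lessapprox\delta^{D(b)}$.

Let $f_0$ be the convolution of $f$ with an $L^1$-normalized Schwartz function at scale $\delta^{b-\tau}$, whose Fourier transform equals $1$ for $|r|\le\delta^{\tau-b}$. Then $\|f_0\|_\infty\lessapprox\delta^{D(b)-D(b-\tau)}$. This is a positive power of $\delta$, because $b$ is a record. Hence
\[
 1\lessapprox\Big|\int(f-f_0)\,d\lambda\Big|^2\lesssim\|f\|_2^2\int_{\delta^{\tau-b}\le|r|\le\delta^{-b}}|\widehat\lambda|^2\lessapprox\delta^{D(b)-(M_1(a_1,b)+M_2(a_2,b))/2-\zeta}.
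\]
As $\zeta$ is arbitrary, (b) follows.
\end{proof}

\subsection{A short list of hyperplanes}
The next lemma is a weak form of the stable committee theorem of \cite{JMW}, with points as voters and hyperplanes as candidates. We include a proof along the lines of theirs.

\begin{lemma}\label{lem:list}
Let $\mu$ be a compactly supported probability measure on $\R^d$, and let $n\ge1$. There is a family $\cL$ of at most $n^2$ hyperplanes such that, for every hyperplane $H$,
\[
 \mu\Big\{x:\dist(x,H)<\min_{H'\in\cL}\dist(x,H')\Big\}\le3/n .
\]
\end{lemma}

\begin{proof}
Write $r_\cL(x)$ for the minimum. First restrict all hyperplanes to a finite set $\mathcal C$. If $H$ and the $n$ members of $\cL$ are drawn independently from any one distribution on $\mathcal C$, then by symmetry the event $\dist(x,H)<r_\cL(x)$ has probability at most $1/(n+1)$ for each $x$. By the minimax theorem, there is a random family $\cL$ of at most $n$ hyperplanes such that
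\[
 \mathbb E\,\mu\{x:\dist(x,H)<r_\cL(x)\}\le1/n\qquad\text{for all }H\in\mathcal C .
\]
Let $t(x)$ be the least median of $r_\cL(x)$. Then $\mu\{\dist(x,H)<t(x)\}\le2/n$ for all $H\in\mathcal C$. For the union $\cL'$ of $n$ independent copies of $\cL$, the event $r_{\cL'}(x)>t(x)$ has probability at most $2^{-n}$. So some realization has $\mu\{r_{\cL'}>t\}\le1/n$, and it satisfies the claim for all $H\in\mathcal C$.

In general it suffices to consider hyperplanes that meet a fixed closed ball containing $\supp\mu$. These form a compact space. Let $\mathcal C$ increase to a dense subset, and take a convergent subsequence of the families. The inequality in the statement is strict, so the bound passes to the limit by Fatou's lemma.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:lower} and \ref{thm:spread}}
Let $\mu$ be a probability measure with $\mu(B_r)\lesssim r^\alpha$, scaled to be supported in $[0,1/(2d)]^d$. Suppose that $\hdim\Delta(\supp\mu)<\sigma'<\sigma$. Choose intervals $I$ with $\sum|I|^{\sigma'}\le1$ that cover every distance infinitely often. Put $\delta_j=2^{-(\sigma/\sigma')^j}$, and let $S_j$ be the union of the intervals with $\delta_{j+1}<|I|\le\delta_j$. Then $S_j$ is $(\delta_j,\sigma)$-small, and
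\begin{equation}\label{eq:io}
 \text{every pair of points of $\supp\mu$ lies in $G_{S_j}$ for infinitely many $j$.}
\end{equation}
Fix disjoint compact sets $X_1,X_2\subset\supp\mu$ of positive measure, and put $\Omega=(X_1\times X_2)\cup(X_2\times X_1)$.

\begin{proof}[Proof of Theorem \ref{thm:spread}]
Take $\alpha=s$, and suppose that the above holds with $\sigma<1-\gamma_m\e$. Proposition \ref{prop:spread} applies at scale $\delta_j$ with $w\lesssim(\sigma/\sigma')^{-\kappa j}$. So $\sum_j(\mu\times\mu)(\Omega\cap G_{S_j})<\infty$. By the Borel--Cantelli lemma, this contradicts \eqref{eq:io}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We may assume that $s>m-1$. Let $\alpha\in(m-1,s)$, and let $\mu$ be an $\alpha$-Frostman measure on a compact subset of $X$. It suffices to contradict \eqref{eq:io} when $\sigma<1-\max\{1,\gamma_m\}\e$. Propositions \ref{prop:flat} and \ref{prop:spread} remain true when $\eta$ is decreased, so fix $\eta<1$ that works for both. Put $\rho_j=\delta_j^\eta$.

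If $\mu(H)>0$ for some hyperplane $H$, apply Proposition \ref{prop:flat} with both measures equal to $\mu|_H$. Borel--Cantelli then contradicts \eqref{eq:io}. So assume that all hyperplanes are $\mu$-null.

For $p\ge1$, Lemma \ref{lem:list} gives a family $\cL_p$ of $O(4^p)$ hyperplanes such that $r_p(x)=\min_{H'\in\cL_p}\dist(x,H')$ satisfies
\begin{equation}\label{eq:list}
 \mu\{x:\dist(x,H)<r_p(x)\}\le2^{-p}\qquad\text{for every hyperplane }H .
\end{equation}
This also holds for $p=0$, with $r_0=\infty$. Let $H_p(y)$ be the first member of $\cL_p$ that is closest to $y$. By \eqref{eq:list}, the restriction of $\mu$ to $\{r_p>\rho_j\}$ satisfies the hypothesis of Proposition \ref{prop:spread} at scale $\delta_j$, with $w=2^{-p}$.

Consider the following subsets of $\Omega$, for $p\ge1$ and large $j$:
\begin{align*}
 E^1_p&=\{\dist(x,H_p(y))<r_{p-1}(x)\},\\
 E^2_j&=G_{S_j}\cap\{r_j(x)>\rho_j\},\\
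 E^3_{p,j}&=G_{S_j}\cap\{r_{p-1}(x)>\rho_j,\ \ \delta_j<r_p(y)\le\rho_j\}&&(p\le j),\\
 E^4_{p,j}&=G_{S_j}\cap\{\dist(x,H_p(y))>\rho_j,\ \ r_p(y)\le\delta_j\}&&(p\le j).
\end{align*}
By \eqref{eq:list}, Proposition \ref{prop:spread} (twice) and Proposition \ref{prop:flat}, their measures are at most a constant times
\[
 2^{-p},\qquad 2^{-j/m}+\delta_j^\eta,\qquad 2^{-p/m}\mu\{\delta_j<r_p\le\rho_j\}+\delta_j^\eta,\qquad 4^p\delta_j^\eta,
\]
respectively. The intervals $(\delta_j,\rho_j]$ have bounded overlap, and $\delta_j$ decays doubly exponentially. So the sum of all these measures is finite. Hence there is $(x,y)\in\Omega$ such that $(x,y)$ and $(y,x)$ lie in only finitely many of the sets. As hyperplanes are null, we may also require that $r_p(x),r_p(y)>0$ for every $p$.

By \eqref{eq:io}, there are arbitrarily large $j$ with $|x-y|\in S_j$. For such $j$, since $(x,y)\notin E_j^2$, there is a least $p\in\{1,\dots,j\}$ with $\min\{r_p(x),r_p(y)\}\le\rho_j$. This $p$ tends to infinity with $j$. By symmetry, assume that $r_p(y)\le\rho_j$. Minimality gives $r_{p-1}(x)>\rho_j$. Since $(x,y)\notin E^3_{p,j}$, we get $r_p(y)\le\delta_j$. Since $(x,y)\notin E_p^1$, we get $\dist(x,H_p(y))>\rho_j$. Thus $(x,y)\in E^4_{p,j}$, which is a contradiction for large $j$.
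\end{proof}

\section{Sharpness}\label{sec:examples}

The construction starts from Lenz's observation (see \cite{Erdos}) that distances between concentric spheres in orthogonal subspaces are constant. We impose a structure of this kind on all pairs of pieces of the set, each pair at its own scale.

\begin{proof}[Proof of Theorem \ref{thm:example}]
The case $s=m$ is trivial. Let $s=m-1+\beta$ with $0\le\beta<1$. We construct a compact set $X$ that carries a probability measure of finite $s$-energy $\mathcal E_s$ and has $\hdim\Delta(X)\le\beta$. Such a set has compact subsets of every dimension in $[0,s]$, so this proves the theorem for all $s<m$.

We use the following standard fact. Suppose that measures with uniformly bounded supports converge weakly and satisfy a uniform Frostman bound with an exponent $s'>s$. Then their $s$-energies converge to that of the limit.

\emph{One step.} Let $\mu$ be a probability measure with a continuous, compactly supported density $f$. Fix a coordinate $i$, numbers $t_1<t_2$, an exponent $\beta''\in(\beta,1)$ and $\iota\in(0,1)$. We claim that there is a measure $\mu'$ of the same kind, with $\supp\mu'\subset\{f>0\}$ and $\mathcal E_s(\mu')\le\mathcal E_s(\mu)+\iota$, such that
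\begin{equation}\label{eq:content}
 \mathcal H^{\beta''}_\infty\{|x-y|^2:\ x,y\in\supp\mu',\ x_i\le t_1,\ y_i\ge t_2\}<\iota .
\end{equation}

Write $\R^d=\R^m\times\R^m$ and $x=(x',x'')$, and fix $t\in(t_1,t_2)$. Take a fine grid of closed cubes, and keep those contained in $\{f>0\}\setminus\{x_i=t\}$. In each cube with $x_i<t$, spread its mass uniformly over its central slice of the form $\{a\}\times\R^m$. In each cube with $x_i>t$, use the central slice of the form $\R^m\times\{b\}$. As the mesh tends to $0$, these measures converge weakly to $\mu$ and satisfy a uniform Frostman bound with exponent $m$. So for a fine grid the energy, after normalization, is as close to $\mathcal E_s(\mu)$ as we wish.

Consider one slice of each kind. For $x=(a,x'')$ and $y=(y',b)$,
\[
 |x-y|^2=|x''-b|^2+|y'-a|^2 .
\]
Delete tiny neighborhoods of $x''=b$ and $y'=a$ from the two slices. Fix $\beta'\in(\beta,\beta'')$, and for small $\delta$ put
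\[
 \psi_\delta=\delta^{\beta'-1}\,\mathbf 1_{\delta^{\beta'}\Z+[0,\delta]} .
\]
Multiply the densities on the two slices by $\psi_\delta(|x''-b|^2)$ and $\psi_\delta(|y'-a|^2)$. The old densities are bounded and Riemann integrable, so the new measures converge weakly to the old ones as $\delta\to0$. The new mass of an $r$-ball is $\lesssim r^m$ for $r\ge\delta^{\beta'}$, is $\lesssim\delta^{\beta'}r^{m-1}$ for $\delta\le r\le\delta^{\beta'}$, and is $\lesssim\delta^{\beta'-1}r^m$ for $r\le\delta$. In all cases it is $\lesssim r^{m-1+\beta'}$, uniformly in $\delta$. So, after normalization, the energy again changes as little as we wish. The squared distances between the two slices now lie in $O(\delta^{-\beta'})$ intervals of length $2\delta$, whose $\beta''$-dimensional content is $O(\delta^{\beta''-\beta'})$.

Treat the finitely many pairs of slices in turn. Supports only shrink, so the earlier covers remain valid. Finally convolve with a narrow smooth bump. This does not increase the energy, and it enlarges the finitely many covering intervals only slightly. The claim follows.

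\emph{Iteration.} Start from any measure $\mu_0$ as above, and apply the step repeatedly with $\iota_n=2^{-n}$ and $\beta_n''\downarrow\beta$. Let every triple $(i,t_1,t_2)$ with rational $t_1<t_2$ occur infinitely often. The supports decrease to a compact set $X$. Any weak limit of the measures $\mu_n$ is carried by $X$ and has finite $s$-energy. By \eqref{eq:content}, for each triple the corresponding squared distances in $X$ form a set of dimension at most $\beta$. Every pair of distinct points is separated by some triple, so $\hdim\Delta(X)\le\beta$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection{Dimensions $4$ and $6$}
The restriction $d\ge8$ comes only from the constant $\gamma_m$ in Lemma \ref{lem:comb}. Our results give
\[
 1-\tfrac{36}{23}(2-s)\le F_4(s)\le s-1,\qquad 1-\tfrac{28}{23}(3-s)\le F_6(s)\le s-2,
\]
for $s\in[1,2]$ and $s\in[2,3]$ respectively. We expect the upper bounds to be sharp, but we have not proved this.

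\subsection{Odd dimensions and pinned distances}
Proposition \ref{prop:flat} splits a hyperplane of $\R^{2m}$ into subspaces of dimensions $m$ and $m-1$, and the examples use two orthogonal $m$-planes. Neither step has an exact counterpart when $d$ is odd. The Fourier estimate averages over both endpoints of a distance, so our lower bounds do not extend to pinned distance sets by this method.

\end{document}
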